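\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pro}{\mathbb P}
\newcommand{\rmi}{\mathrm i}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Sz}{\mathcal S}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bc}{\mathbf c}

\title{The stability for the Helmholtz Cauchy problem\\ and surfaces of least area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for $\Delta u+k^2u+Vu=0$ at large wavenumber $k$, with no convexity assumption on the data surface $\Sigma$.

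For almost every $V$ in a family of arbitrarily small smooth perturbations of any bounded potential, stability is governed by the cut of least area that separates $\Sigma$ from the rest of the boundary. On the side of $\Sigma$ the problem is H\"older stable, with exponent arbitrarily close to one and a constant quasi-polynomial in $k$. On the other side it is exponentially unstable.

Both results come from one count of the degrees of freedom of a wave, which takes the place of pseudoconvexity.
\end{abstract}

\section{Introduction}

In 1960 John \cite{John} used Bessel functions of high order to show that the continuation of solutions to $\Delta u+k^2u=0$ from a disk to a larger one admits no H\"older estimate uniform in $k$. More than forty years later, Hrycak and Isakov \cite{HI} found the opposite behaviour: when one continues into the convex hull of the data surface, stability improves as $k$ grows. Anyone who wishes to locate scatterers from partial measurements needs to know where one behaviour ends and the other begins.

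For a fixed equation, Alessandrini, Rondi, Rosset and Vessella \cite{ARRV} proved H\"older stability in the interior under nearly minimal assumptions. In their concluding remarks they ask how the constant and the exponent can be optimized together, with respect to the geometry and to the coefficients, and they single out the dependence on $k$. Here we determine, for almost every potential, where the constant must grow exponentially with $k$ and where it need not.

\subsection{Instability and increasing stability}

In general the H\"older estimate holds with a constant $e^{Ck}$, see Garc\'ia-Ferrero, R\"uland and Zato\'n \cite{GRZ}. Berge and Malinnikova \cite{BM} proved that this growth occurs in the three-spheres inequality. Estimates without exponential loss were obtained under convexity conditions in \cite{HI}, by Subbarayappa and Isakov \cite{SI}, and by Burman, Nechita and Oksanen \cite{BNO}. Without convexity, Isakov and Kindermann \cite{IK} obtained them on suitable subspaces of solutions.

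The usual explanation is geometrical optics, as in the control theory of Bardos, Lebeau and Rauch \cite{BLR}. Take a rectangle, as in Hadamard's example, and assign Cauchy data on its two horizontal sides. The function
\begin{equation}\label{beam}
\Re\int_{S^1}e^{\rmi k\omega\cdot(x-x_0)+k(\omega_1-1)}\,d\omega
\end{equation}
solves $\Delta u+k^2u=0$. It has polynomial size on the horizontal line through $x_0$ and is exponentially small away from it. Thus the problem is exponentially unstable at every point of every rectangle.

We shall see that this is a peculiarity of the unperturbed equation. After adding an arbitrarily small smooth random potential, the exponential instability disappears from the \emph{whole} rectangle if the data are given on the longer sides. It persists in the whole rectangle if they are given on the shorter ones.

\subsection{Random perturbations and minimal cuts}

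A surface can transmit a number of waves proportional to $k^{n-1}$ times its area. One may therefore expect a generic medium to transmit as much information as its narrowest cross-section allows. Such max-flow min-cut principles are known for random tensor networks, see Hastings \cite{Has} and Hayden et al.\ \cite{Hay}, where they model the minimal surface formula of Ryu and Takayanagi \cite{RT}. We use them only as an analogy.

Our analysis is closer to the work of Hager and Sj\"ostrand \cite{HS} and Sj\"ostrand \cite{Sj} on small random perturbations of non-selfadjoint operators, from which we take the use of regularized determinants. Exponentially small singular values of an exponentially conjugated operator were counted, for $\overline\partial$ on a Riemann surface, by Hitrik, Sj\"ostrand and Vogel \cite{HSV}.

\subsection{The scheme of the proof}

\begin{enumerate}[I)]
\item We conjugate a Green operator with a smooth weight $e^{t\varphi}$ and compute the product of its large singular values. Its logarithm is proportional to $tk^{n-1}\int|\nabla\varphi|$.
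\item By convexity, we extend the lower bound to weights with no regularity.
\item We take as weight the amplitude of the solution itself. The determinant becomes a Jacobian with respect to the random parameters. Hence the probability of an amplitude profile is governed by its total variation.
\item We exclude that a solution concentrates on a set of small measure.
\item We compare the profile of a solution having small Cauchy data with a profile of least variation.
\end{enumerate}

\subsection{The main hypotheses and statements}

Let $n\ge2$ and $Q=(0,1)^n$. Let $\Omega$ be a Lipschitz domain with $\overline\Omega\subset Q$; the inclusion only fixes the unit of length. Let $\Sigma$ be an open subset of $\partial\Omega$ such that $\overline\Sigma\setminus\Sigma$ has zero surface measure, and let $\Sigma'=\partial\Omega\setminus\Sigma$. Potentials and solutions are real-valued.

Fix $V_0\in L^\infty(Q)$, $\varepsilon_0>0$ and $b\in C_c^\infty(Q)$ with $b\ge0$, $b\not\equiv0$. Let $\alpha_{j,z}$ be independent random variables, uniform on $[-1,1]$, and set
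\begin{equation}\label{model}
V(x)=V_0(x)+\varepsilon_0\sum_{j\ge0}e^{-j^2}\sum_{z\in\Z^n}\alpha_{j,z}\,b(2^jx-z),\qquad L=\Delta+k^2+V.
\end{equation}
The potential does not depend on $k$, and each derivative of $V-V_0$ is $O(\varepsilon_0)$. For a solution $u\in H^1(\Omega)$ to $Lu=0$ we measure the Cauchy data, as in \cite{ARRV}, and the a-priori bound by
\[
\eta=\|u\|_{H^{1/2}(\Sigma)}+\|\partial_\nu u\|_{H^{-1/2}(\Sigma)},\qquad E=\|u\|_{H^1(\Omega)}.
\]

\begin{defin}[Cuts of least area]
For $v\in BV(\Omega)$ let
\[
\A(v)=\int_\Omega|Dv|+\int_{\partial\Omega}|v-1_\Sigma|.
\]
For a set $F\subset\Omega$, $\A(1_F)$ is the area of the cut separating $F\cup\Sigma$ from $(\Omega\setminus F)\cup\Sigma'$. Among the sets minimizing $\A(1_F)$ there are a smallest one, $W^-$, and a largest one, $W^+$ (Lemma~\ref{geom}). By the density estimates for perimeter minimizers, each agrees almost everywhere with the open set of points having a neighbourhood almost contained in it. We always use these open representatives.
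\end{defin}

\begin{theorem}[Stability inside the cut]\label{main}
There exists $p$, only depending on $n$, such that almost surely the following holds. For every compact $K\subset W^-$ and every $\delta\in(0,1)$ there are $c,k_0>0$ such that, for every $k\ge k_0$ and every solution $u\in H^1(\Omega)$ to $Lu=0$,
\begin{equation}\label{stab}
\sup_K|u|\le e^{(\log k)^p}\,\eta^\delta E^{1-\delta}+e^{-ck}E.
\end{equation}
\end{theorem}

\begin{theorem}[Instability outside the cut]\label{sharp}
Almost surely the following holds. For every open $O\subset\Omega$ not contained in $W^+$ and every $\delta\in(0,1)$ there are $c,k_0>0$ such that, for every $k\ge k_0$ and every $t\in[(\log k)^4,ck]$, some solution to $Lu=0$ in $\Omega$ satisfies
\[
E\le1,\qquad \eta\le e^{-t},\qquad \|u\|_{L^2(O)}\ge e^{-\delta t}.
\]
\end{theorem}

Taking $t$ proportional to $k$, we see that a H\"older estimate on $O$ needs an exponentially large constant, whatever its exponent. When the cut of least area is unique, $W^-=W^+$ and the two theorems are complementary.

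Step IV) is the following local result.

\begin{theorem}[Spreading of solutions]\label{spread}
There exist $p_0\ge4$, only depending on $n$, and $c>0$ such that almost surely, for all large $k$, the following holds. Let $B_r(x_0)\subset Q$ and $(\log k)^{p_0}\le\theta\le ckr$. If $Lu=0$ and $|u(x)|\le e^{\theta|x-x_0|/r}|u(x_0)|$ in $B_r(x_0)$, then
\[
\big|\{x\in B_r(x_0):|u(x)|\ge e^{-\theta}|u(x_0)|\}\big|\ge cr^n.
\]
\end{theorem}

\begin{remark}
Let $\Omega$ be a rectangle, with $\Sigma$ its horizontal sides, of length $a_1$, and with vertical sides of length $a_2$. If almost every horizontal segment meets $F$ in positive length, the horizontal variation alone contributes at least $2a_2$ to $\A(1_F)$. Then $\A(1_F)>2a_2$ unless $F=\Omega$. Otherwise almost every vertical segment meets $\Omega\setminus F$, and $\A(1_F)>2a_1$ unless $F=\emptyset$. Hence $W^\pm=\Omega$ if $a_1>a_2$ and $W^\pm=\emptyset$ if $a_1<a_2$, as announced.
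\end{remark}

\subsection{Concluding remarks}

\begin{enumerate}[1)]
\item Intersection with a half-space decreases perimeter. So $W^-$ contains the part of $\Omega$ outside the convex hull of $\Sigma'$, which is the region reached in \cite{HI}. In the rectangle that region is empty.
\item By \eqref{beam}, Theorem~\ref{main} is false for $V=0$, so the exceptional null set cannot be removed. If $V_0$ is smooth and a line through $K$ misses $\overline\Sigma$, Gaussian beams give $\eta=O(k^{-\infty})E$. Then the constant in \eqref{stab} cannot be polynomial.
\item We do not determine the best $p$, and we claim nothing on $W^+\setminus W^-$. The threshold $k_0$ depends on the realization of $V$. The proof uses the translation invariance of $\Delta+k^2$, and we do not treat variable principal parts.
\end{enumerate}

Sections~\ref{s2}--\ref{s6} carry out steps I)--V), in this order.

\section{The basic determinant formula, smooth weights}\label{s2}

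From now on $k$ is large, and $C,c$ are positive constants independent of $k$, of the parameters $t,\theta$, of the solutions and of the realization of $V$. Let $\kappa\ge1$ bound $\|V\|_\infty$ for all realizations. This section and the next are deterministic, and are uniform over all potentials with $\|V\|_\infty\le\kappa$.

We obtain a Green operator without resonances by a device of H\"ahner \cite{Hah}. Let $\mathcal H$ consist of the functions on $\R^n$ that change sign under $x\mapsto x+e_1$ and are $1$-periodic in the other variables, with the norm $\|\cdot\|$ of $L^2(Q)$. A function given on a cube of side at most $1$ is extended to an element of $\mathcal H$. The potential and the weights are regarded as functions on $\T=\R^n/\Z^n$. Set
\[
P=e^{-\kappa x_1}Le^{\kappa x_1}=(\nabla+\kappa e_1)^2+k^2+V.
\]
A superscript $0$ refers to $V=0$. The frequencies of $\mathcal H$ satisfy $|\xi_1|\ge\pi$, so the imaginary part of the symbol of $P^0$ has modulus at least $2\pi\kappa$. Hence
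\begin{equation}\label{neumann}
G=P^{-1}=\sum_{j\ge0}(-G^0V)^jG^0,\qquad \|G^0V\|\le\frac1{2\pi},\qquad\|G\|\le1.
\end{equation}
For $\varphi\in C^\infty(\T)$ and $1\le t\le k$ let
\[
P_\varphi=e^{t\varphi}Pe^{-t\varphi}=(\nabla+\kappa e_1-t\nabla\varphi)^2+k^2+V,\qquad G_\varphi=P_\varphi^{-1}.
\]
Integration by parts gives
\begin{equation}\label{energy}
\|w\|_{H^1}\le C\big(k\|w\|+k^{-1}\|P_\varphi w\|\big),
\end{equation}
and likewise for $P_\varphi^*$. Let $\sigma_1\le\sigma_2\le\dots$ be the singular values of $P_\varphi$, and put
\[
N(\sigma)=\#\{i:\sigma_i\le\sigma\},\qquad \Sz(\varphi)=\sum_i\log^+\frac k{\sigma_i},\qquad \Xi=\frac{\omega_{n-1}}{(2\pi)^{n-1}}\,tk^{n-1},
\]
where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$. For a bounded operator $T$ we write $s_1(T)\ge s_2(T)\ge\dots$ for its approximation numbers. The total variation on $\T$ is denoted by $\TV$. Asymptotic statements refer to sequences with
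\begin{equation}\label{regime}
t/(\log k)^3\to\infty,\qquad t/k\to0.
\end{equation}
What holds eventually along every such sequence holds whenever $C(\log k)^3\le t\le ck$.

\begin{theorem}[Determinant formula]\label{szego}
If $\varphi$ is a Morse function, then $\Sz(\varphi)=(\TV(\varphi)+o(1))\,\Xi$.
\end{theorem}

We first count the small singular values.

\begin{lemma}\label{count}
If $\varphi$ is Morse, $1\le t\le k$ and $\sqrt t\le s\le t$, then $N(sk)\le Cs^2k^{n-1}/t$. In particular $N(\sqrt t\,k)\le Ck^{n-1}$. If $\varphi=0$ and $1\le s\le k$, then $N(sk)\le Csk^{n-1}$.
\end{lemma}

\begin{proof}
The last statement is a count of lattice points in a shell of width $Cs$. For the first, take a partition $\sum\chi_\nu^2=1$ subordinate to cubes $Q_\nu$ of side comparable to $1/s$, with bounded overlap and $|\nabla^j\chi_\nu|\le Cs^j$. Let $x_\nu$ maximize $|\nabla\varphi|$ on $\overline{Q_\nu}$, and let
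\[
p_\nu(\xi)=k^2+t^2|\nabla\varphi(x_\nu)|^2-|\xi|^2-2\rmi t\nabla\varphi(x_\nu)\cdot\xi .
\]
Let $w$ lie in the span of the singular vectors with $\sigma_i\le sk$. Since $t/s\le s$, commuting with $\chi_\nu$ and freezing the coefficients both produce errors bounded by $Cs(|\nabla w|+k|w|)$. By \eqref{energy},
\[
\sum_\nu\|p_\nu(-\rmi\nabla)(\chi_\nu w)\|^2\le (C_1sk)^2\sum_\nu\|\chi_\nu w\|^2.
\]
Expand $\chi_\nu w$ in Fourier series on $Q_\nu$. If all coefficients with $|p_\nu(\xi)|\le2C_1sk$ vanish, then $w=0$. These frequencies belong to a lattice of spacing comparable to $s$. They lie in a shell of radius comparable to $k$ and width $Cs$, and in a central slab of width $Csk/(t|\nabla\varphi(x_\nu)|)$. Therefore
\[
N(sk)\le C\sum_\nu\frac{s^{-n}s^2k^{n-1}}{t|\nabla\varphi(x_\nu)|}\le\frac{Cs^2k^{n-1}}t\int_\T\frac{dx}{|\nabla\varphi|}.
\]
The integral is finite because $\varphi$ is Morse and $n\ge2$.
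\end{proof}

\begin{corollary}\label{width}
Let $\Lambda\ge1$ and let $B$ be a ball of radius $\ell\le1/9$, with $k\ell$ large. There is a space $Z$ of solutions to $Lu=0$ in $3B$, depending on $V$ only through $V|_{3B}$, with $\dim Z\le C_\Lambda(k\ell)^{n-1}$, such that the $L^2(3B)$-projection $u'$ on $Z$ of any solution $u$ satisfies
\[
\|u-u'\|_{H^1(B)}\le Cke^{-\Lambda k\ell}\|u\|_{L^2(3B)}.
\]
\end{corollary}

\begin{proof}
Consider the restriction of solutions from $L^2(3B)$ to $L^2(2B)$, and let $Z$ be spanned by the singular vectors with singular value at least $e^{-\Lambda k\ell}$. The estimate follows from Caccioppoli's inequality. To bound $\dim Z$, rescale so that $\ell=1/9$ and $B$ is concentric with $Q$. Choose $\chi\in C_c^\infty(3B)$ equal to $1$ near $\overline{2B}$, and a Morse function with $\varphi\ge\Lambda$ on $2B$ and $\varphi\le0$ on $\operatorname{supp}\nabla\chi$. For $t=k$, $u\in Z$ and $w=e^{k\varphi-\kappa x_1}\chi u$ we have $\|P_\varphi w\|\le Ck\|u\|_{L^2(3B)}\le Ck\|w\|$. Thus $\dim Z\le N(k^{3/2})$.
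\end{proof}

\begin{proof}[Proof of Theorem~\ref{szego}]
We compute one determinant twice, for the given weight and for $\varphi=0$. Let $l=n+1$ and, for a large fixed $M$,
\[
\tau(z)=1-\Big(\frac{\rmi M}{z+\rmi M}\Big)^l.
\]
Apart from a simple zero at $0$, the zeros and the pole of $\tau$ lie in $|\Im z|\ge cM$. For each such point $z$ put $D_z=tk(\Delta+k^2-ztk)^{-1}$, and write $P_\varphi=\Delta+k^2+tkR$. In operator norm,
\[
\|D_z\|+\|k^{-1}\nabla D_z\|\le C/M,\qquad RD_z=-2\nabla\varphi\cdot k^{-1}\nabla D_z+o(1).
\]
For $M$ large the series
\begin{equation}\label{res}
tk(P_\varphi-ztk)^{-1}=D_z\sum_{j\ge0}(-RD_z)^j
\end{equation}
thus converges geometrically. Let $B=\rmi Mtk(P_\varphi+\rmi Mtk)^{-1}$ and $T=\tau(P_\varphi/tk)=1-B^l$. Factoring $\tau$, we obtain
\begin{equation}\label{factor}
T^{-1}=Y(1+\rmi Mtk\,G_\varphi),\qquad \|Y\|+\|Y^{-1}\|\le C.
\end{equation}

Write $|\xi|^2=k^2-tk\rho$ and $\omega=\xi/|\xi|$. The multipliers $D_{-\rmi M}$ and $k^{-1}\partial_jD_{-\rmi M}$ have symbols $(\rho+\rmi M)^{-1}$ and $\rmi k^{-1}\xi_j(\rho+\rmi M)^{-1}$. Their norms in the Schatten class of exponent $l$ are $O(\Xi^{1/l})$. Their commutators with a continuous function have norm $o(\Xi^{1/l})$ in that class. Indeed, commuting with a fixed exponential amounts to a bounded shift of $\xi$, which gains a factor $1/t$, and trigonometric polynomials are dense.

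Consider a product of at least $l$ factors $B$ or $B^*$. Insert \eqref{res} and move all functions of $x$ to the left. The trace of each resulting term is an integral in $x$ times a Riemann sum in $\xi$. So the trace of the product, divided by $tk^{n-1}$, tends to the integral of the same product of the function $\rmi M/(\zeta+\rmi M)$ and its conjugate, where
\[
\zeta=\rho-2\rmi\nabla\varphi(x)\cdot\omega,\qquad d\nu=\tfrac12(2\pi)^{-n}dx\,d\omega\,d\rho\quad\text{on }\T\times S^{n-1}\times\R .
\]
This applies to the powers of $T^*T-1$, which has bounded norm and trace norm $O(\Xi)$. By the Weierstrass theorem, for fixed small $\epsilon>0$,
\[
\tfrac12\tr\log\max(T^*T,\epsilon^2)=tk^{n-1}\Big(\int\log\max(|\tau(\zeta)|,\epsilon)\,d\nu+o(1)\Big).
\]
The left-hand side equals $\log|\det T|+\sum_i\log^+(\epsilon s_i(T^{-1}))$. By \eqref{factor}, the last sum lies between the two values of
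\[
\sum_i\log^+\frac{\epsilon' tk}{\sigma_i}=\Sz(\varphi)+\int_k^{\epsilon'tk}N(\sigma)\frac{d\sigma}\sigma
\]
at $\epsilon'=c\epsilon$ and $\epsilon'=C\epsilon$. By Lemma~\ref{count} the integral is at most $C\epsilon\Xi+o(\Xi)$. Letting $\epsilon\to0$,
\begin{equation}\label{twice}
\log|\det T|+\Sz(\varphi)=tk^{n-1}\Big(\int\log|\tau(\zeta)|\,d\nu+o(1)\Big).
\end{equation}

Now $\det T$ does not depend on $\varphi$, because the operators $P_\varphi$ are similar. Also $\Sz(0)\le Ck^{n-1}\log k$, by \eqref{neumann} and Lemma~\ref{count}. In the strip $|\Im z|<cM$ we have $\Delta\log|\tau|=2\pi\delta_0$. Hence $I(y)=\int\log|\tau(\rho+\rmi y)|\,d\rho$ satisfies $I(y)+I(-y)-2I(0)=2\pi|y|$ there. Subtract \eqref{twice} for $\varphi=0$ and use the symmetry $\omega\mapsto-\omega$. We get
\[
\frac{\Sz(\varphi)}{tk^{n-1}}\to\frac\pi{(2\pi)^n}\int_\T\int_{S^{n-1}}|\nabla\varphi\cdot\omega|\,d\omega\,dx=\frac{\omega_{n-1}}{(2\pi)^{n-1}}\TV(\varphi).\qedhere
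\]
\end{proof}

\section{The determinant inequality for rough weights}\label{s3}

Divide $Q$ into dyadic cubes $q$ of side $h\in(\frac12k^{-n-7},k^{-n-7}]$. We write $\varphi_q$ for the value of $\varphi$ at the centre of $q$. A function $\beta$ is \emph{admissible for $q$} if it is supported in the concentric cube $3q$, $\int\beta=1$ and $0\le\beta\le C(k^2/h)^n$. Given admissible functions $\beta_q$ and a function $v$ that is constant on each $q$, we consider the matrix
\[
\G^v_{qq'}=e^{t(v_q-v_{q'})}\int_qG\beta_{q'}.
\]
A minor of order zero equals $1$.

\begin{theorem}[Determinant inequality]\label{rough}
Along a sequence \eqref{regime}, let the potentials and the admissible functions be arbitrary, and let $v$ converge weakly-$*$ in $L^\infty(\T)$ to $v_\infty$. Let $\mathcal M$ be the largest modulus of a minor of $\G^v$ of order at most $k^{n-1}\log k$. Then
\[
\liminf\ \Xi^{-1}\log\mathcal M\ge\TV(v_\infty).
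\]
\end{theorem}

The proof rests on a supporting hyperplane that does not depend on $V$. Recall that the norm of the exterior power $\wedge^mT$ is $s_1(T)\cdots s_m(T)$.

\begin{lemma}\label{support}
Let $\varphi$ be Morse. There are an integer $m\le Ck^{n-1}$ and a function $\mu$ with $\|\mu\|_{L^1(\T)}\le2m$, depending only on $\varphi,k,t,\kappa$, such that, uniformly for bounded $v$,
\begin{equation}\label{hyper}
\log\|\wedge^m\G^v\|\ge\TV(\varphi)\,\Xi+t\int_\T\mu\,(v-\varphi)-o(\Xi).
\end{equation}
The same holds, uniformly, if $\varphi$ and $\mu$ are translated by the same vector.
\end{lemma}

\begin{proof}
Put $\lambda=\log k$. Since $N^0(k)\le Ck^{n-1}$, by the pigeonhole principle there is $\sigma\in[\lambda,k/\lambda]$ such that $m=N^0(\sigma)$ and $m'=N^0(\lambda\sigma)$ differ by $o(k^{n-1})$. Let $w_i,z_i$, $i\le m$, be the first right and left singular vectors of $P^0_\varphi$, and set $\mu=\sum_{i\le m}(w_i^2-z_i^2)$. The potential moves each singular value by at most $\kappa$. So those of $P_\varphi$ satisfy
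\[
\sigma_m\le2\sigma,\qquad\sigma_{m+1}\ge1,\qquad\sigma_{m'}\le2k,\qquad\sigma_{m'+1}\ge\lambda\sigma/2.
\]

Let $T$ be the matrix $\G^v$ for $v_q=\varphi_q$. Then $T=J_1^*G_\varphi J_2$, where $J_0,J_1,J_2$ send the $q$-th basis vector to
\[
h^{-n/2}1_q,\qquad h^{-n/2}e^{t(\varphi_q-\varphi)}1_q,\qquad h^{n/2}e^{t(\varphi-\varphi_q)}\beta_q,
\]
respectively. Here $J_0$ is an isometry, $\|J_1\|\le2$ and $\|J_2\|\le Ck^n$. By Poincar\'e's inequality on the cubes $3q$,
\begin{equation}\label{poinc}
\|w-J_0J_0^*w\|+|(J_1-J_0)^*w|+|(J_2-J_0)^*w|\le k^{-5}\|w\|_{H^1}.
\end{equation}

Split the singular value expansion as $G_\varphi=G'+G''$, with $G'$ of rank $m'$. By \eqref{energy} and \eqref{poinc}, $J_1^*$ and $J_2^*$ are bounded below by $1/2$ on the ranges of $G'$ and $G'^*$, respectively, and $\|G''\|+\|G''J_2\|\le C/(\lambda\sigma)$. Consequently $s_{m'+1}(T)\le C/(\lambda\sigma)$, and $s_i(T)\ge1/(8\sigma_i)$ for $i\le m$. By Theorem~\ref{szego},
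\begin{equation}\label{base}
\log\|\wedge^mT\|\ge\Sz(\varphi)-Ck^{n-1}\log k=(\TV(\varphi)-o(1))\,\Xi.
\end{equation}

Let $\Pi_j$ project on the first $j$ left singular vectors of $T$. Fix $i\le m$ and let $f=P_\varphi w_i$, so that $\|f\|\le2\sigma$. There is a vector $\bc$ with $G'J_2\bc=G'f$ and $|\bc|\le4\sigma$. Then $J_1^*w_i-T\bc=J_1^*G''(f-J_2\bc)$ and $(1-\Pi_{m'})T\bc$ are both $O(1/\lambda)$. By \eqref{poinc},
\[
\|w_i-J_0\Pi_{m'}J_0^*w_i\|\le C/\lambda.
\]
So the squared Hilbert--Schmidt distance between $J_0\Pi_{m'}J_0^*$ and $\sum_{i\le m}w_i\otimes w_i$ is at most $m'-m+Cm/\lambda^2=o(k^{n-1})$. The ranks are $O(k^{n-1})$, so the distance in trace norm is $o(k^{n-1})$ too. This remains true with $\Pi_m$ in place of $\Pi_{m'}$. The same argument for the adjoints compares the projection $\Pi_m'$ on the first $m$ right singular vectors of $T$ with $\sum_{i\le m}z_i\otimes z_i$.

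Finally, $\G^v=e^DTe^{-D}$, where $D$ is diagonal with entries $t(v_q-\varphi_q)$. By the three-lines theorem, $s\mapsto\log\|\wedge^m(e^{sD}Te^{-sD})\|$ is convex. Testing on the exterior products of the first $m$ singular vectors of $T$ shows that $\tr D(\Pi_m-\Pi'_m)$ is a subgradient at $s=0$. By the previous paragraph this trace is $t\int\mu(v-\varphi)+o(\Xi)$. Together with \eqref{base}, this proves \eqref{hyper}.

For the last assertion, observe that $P^0$ commutes with translations. Translating $\varphi$ in $P_\varphi$ is therefore unitarily equivalent to translating $V$, and all the estimates are uniform in $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rough}]
Let $\varphi,\varphi'$ be Morse. For $v_q=\varphi'_q$, the factorization through $G_{\varphi'}$ bounds the left-hand side of \eqref{hyper} by $\Sz(\varphi')+o(\Xi)$. Hence $t\int\mu(\varphi'-\varphi)\le(\TV(\varphi'-\varphi)+o(1))\Xi$. Morse functions are dense in $C^1$, so
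\begin{equation}\label{mubound}
\Big|t\int\mu f\Big|\le(\TV(f)+o(1))\,\Xi\qquad\text{for every }f\in C^\infty(\T).
\end{equation}
Now let $v$ be as in the statement. Average \eqref{hyper} over translations, against an even mollifier $\varrho$. The left-hand side is unchanged, and the integral becomes $\int\mu(v*\varrho-\varphi)$. Since $v*\varrho\to v_\infty*\varrho$ uniformly, \eqref{mubound} gives
\[
\liminf\ \Xi^{-1}\log\|\wedge^m\G^v\|\ge\TV(\varphi)-\TV(v_\infty*\varrho-\varphi).
\]
Moreover $\|\wedge^m\G^v\|\le h^{-nm}\mathcal M$. Let $\varphi\to v_\infty*\varrho$ in $C^1$, and then let $\varrho$ shrink to a point.
\end{proof}

\section{The probability of an amplitude profile}\label{s4}

Fix $j_*$ with $2^{-j_*}\in(\frac12hk^{-2},hk^{-2}]$. At wavenumber $k$ we only use the randomness of $\alpha_z=\alpha_{j_*,z}$, and condition on the other levels. We also introduce auxiliary independent variables $g_q$, uniform on $[-1,1]$. Given numbers $H_q$, set
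\begin{equation}\label{U}
U=G\Big(f_0+\sum_qg_qH_q1_q\Big),\qquad U_q=\int_qU.
\end{equation}
When $f_0=0$ and $e^{-3t}\le H_q\le e^{3t}$, we call \emph{profile} of $U$ the step function $v$ defined by
\[
e^{-tv_q}=\max\big\{H_q,\ h^{-n/2}\|U\|_{L^2(q)}\big\}.
\]
It satisfies $|v|\le4$. Events defined below by the existence of a solution are projections of Borel sets, hence measurable for the completed measure.

\begin{theorem}[Probability of a profile]\label{ldp}
Let $\mathcal C\subset L^\infty(\T)$ be weakly-$*$ compact, with $\TV>\Theta\ge0$ on $\mathcal C$. Then, eventually in the regime \eqref{regime} and uniformly in the $H_q$,
\[
\Pro_{\alpha,g}(v\in\mathcal C)\le e^{-\Theta\,\Xi}.
\]
\end{theorem}

We need two lemmas.

\begin{lemma}\label{bezout}
Freeze any subset of the variables $\alpha_z,g_q$, and call the others $\zeta_j$. Suppose that $f_0$ does not depend on the $\zeta_j$, and that $\|f_0\|,|H_q|\le e^k$. For $1\le m\le k^n$ and $S\ge0$, the probability that the matrix
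\[
\frac{\partial U_q/\partial\zeta_j}{|U_q|+e^{-k^2}}
\]
has a minor of order at most $m$ and modulus at least $e^S$ is at most $k^{Cm}e^{-S}$.
\end{lemma}

\begin{proof}
Truncate \eqref{neumann} at $j\le k^{n+3}$. This changes $U_q$ and its first derivatives by at most $e^{-k^{n+3}}$. The entries of the matrix are at most $e^{2k^2}$, so the minors change by at most $1/2$. The $U_q$ are now polynomials of degree at most $k^{n+4}$.

There are at most $k^{Cm}$ minors. Fix one, of order $m'$, and freeze all variables except those of its columns. By B\'ezout's theorem, the map from these variables to the $m'$ chosen $U_q$ has at most $k^{(n+4)m'}$ nondegenerate preimages at each point. By the area formula, the set where the minor is at least $e^S/2$ in modulus has measure at most
\[
2e^{-S}k^{(n+4)m'}\Big(\int_{|y|\le e^{2k}}\frac{dy}{|y|+e^{-k^2}}\Big)^{m'}\le k^{Cm}e^{-S}.\qedhere
\]
\end{proof}

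\begin{lemma}\label{ascent}
Let $x\in q$ and $|U(x)|\ge e^{-k}$. Suppose that $|U|\le e^k$ and $|PU|\le|U(x)|$ in $3q$. Then there are a variable $\alpha_z$, whose bump is supported in $3q$, and a function $\beta$ admissible for $q$, such that
\[
\partial U/\partial\alpha_z=\gamma\,G\beta,\qquad|\gamma|\ge e^{-C(\log k)^2}|U(x)|.
\]
\end{lemma}

\begin{proof}
Put $r=hk^{-3/2}$, and let $y$ maximize $|U(y)|e^{-|y-x|/r}$ on $\overline{2q}$. Then $|y-x|\le2kr=o(h)$, $|U(y)|\ge|U(x)|$, and $|U|\le e|U(y)|$ on $B_r(y)$. By the interior gradient estimate, $|U-U(y)|\le|U(y)|/2$ on $B_{cr}(y)$. This ball contains the support of some $b_z=b(2^{j_*}\cdot-z)$. Since $\partial U/\partial\alpha_z=-\varepsilon_0e^{-j_*^2}G(b_zU)$, we take $\beta=b_zU/\int b_zU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ldp}]
Fix a realization with $v\in\mathcal C$. To every $q$ we associate a variable $\zeta(q)$ and an admissible $\beta_q$ with
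\[
\partial U/\partial\zeta(q)=\gamma_qG\beta_q,\qquad|\gamma_q|\ge e^{-C(\log k)^2}e^{-tv_q}.
\]
If some $q'\subset3q$ has $H_{q'}\ge e^{-tv_q}$, we take $\zeta(q)=g_{q'}$. Otherwise there is $x\in q$ with $|U(x)|\ge e^{-tv_q}\ge\sup_{3q}|PU|$, and Lemma~\ref{ascent} applies.

By lower semicontinuity, $\TV>\Theta'$ on $\mathcal C$ for some $\Theta'>\Theta$. By Theorem~\ref{rough} and compactness, eventually every such realization gives a minor of $\G^v$ of order at most $k^{n-1}\log k$ and modulus at least $e^{\Theta'\Xi}$. Its columns belong to distinct variables, since otherwise two of them would be proportional. Also $|U_q|+e^{-k^2}\le2e^{-tv_q}$. So Lemma~\ref{bezout} applies with $S=\Theta'\Xi-Ck^{n-1}(\log k)^3$.
\end{proof}

The matching lower bound uses only the variables $g$.

\begin{lemma}\label{lower}
Let $\psi$ be Morse, $f_0=0$ and $0\le H_q\le e^{-t\psi_q}$. For every $V$,
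\[
\Pro_g\big(\|e^{t\psi}U\|\le2\big)\ge e^{-(\TV(\psi)+o(1))\Xi}.
\]
If $H_q=e^{-t\psi_q}$ for all $q$, the same holds with $U-w$ in place of $U$, uniformly over all $w$ with $\|e^{t\psi}Pw\|\le h^{2n}$.
\end{lemma}

\begin{proof}
Write $e^{t\psi}U=G_\psi Fg$, where $\|Fg\|\le2$ on the cube $\mathcal I=\{|g_q|\le1\}$. Split $G_\psi=G'+G''$, where $G'$ contains the terms with $\sigma_i\le k$, and let $Z=\{g:\|G'Fg\|\le1\}$. The set $G'F\mathcal I$ lies in an ellipsoid of dimension $N(k)\le Ck^{n-1}$ with semiaxes $2/\sigma_i$. So $\mathcal I$ is covered by $k^{CN(k)}e^{\Sz(\psi)}$ translates of $Z$. By the Brunn--Minkowski inequality, no translate meets $\mathcal I$ in a larger volume than $Z$ does. Since $\|G''\|\le1/k$, Theorem~\ref{szego} gives the first claim.

In the second case $F=h^{n/2}J_2$, with $\beta_q=h^{-n}1_q$. As in Lemma~\ref{support}, there is $g^0$ with $G'Fg^0=G'e^{t\psi}Pw$ and $|g^0|\le h^n$. The set $g^0+(1-h^n)(Z\cap\mathcal I)$ lies in $\mathcal I$ and has at least a quarter of the volume of $Z\cap\mathcal I$. On it, $\|e^{t\psi}(U-w)\|\le2$.
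\end{proof}

\section{Spreading of solutions}\label{s5}

Weak limits of profiles do not detect sets of small measure, and this is why Theorem~\ref{spread} is needed. We use the following theorem of Logunov and Malinnikova \cite[Theorem~2.1]{LM}. If $\operatorname{div}(A\nabla w)=0$ in a bounded domain $D$, with $A$ symmetric, uniformly elliptic and Lipschitz, if $K\subset D$ is compact and if $F\subset K$ has positive measure, then
\[
\sup_K|w|\le C(\sup_F|w|)^\gamma(\sup_D|w|)^{1-\gamma}.
\]
Here $C,\gamma>0$ only depend on $D$, $K$, a lower bound for $|F|$ and the constants of $A$.

\begin{lemma}\label{half}
There exists $\Lambda_1\ge1$, only depending on $n$, with the following property. Let $\ell\le c$ and $\theta\ge\max(1,k\ell)$. If $Lu=0$ and $|u|\le e^\theta\sup_{B_\ell}|u|$ in $B_{3\ell}$, then $|u|\ge e^{-\Lambda_1\theta}\sup_{B_\ell}|u|$ on at least half of $B_\ell$.
\end{lemma}

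\begin{proof}
As in \cite[Lemmas 4.2, 4.3]{ARRV}, there is a solution to $\Delta w_0+Vw_0=0$ in $B_{3\ell}$ with $1/2\le w_0\le2$ and $|\nabla w_0|\le1/\ell$. Then $w=e^{ks}u(x)/w_0(x)$ solves $\operatorname{div}(w_0^2\nabla w)=0$ in $B_{3\ell}\times(-3\ell,3\ell)$. Rescale, and apply the theorem just quoted to the product of a sublevel set of $|u|$ in $B_\ell$ with $(-\ell,\ell)$.
\end{proof}

Below, $Q_r$ is the cube with centre $x_0$ and half-side $r$.

\begin{lemma}\label{step}
There exist $\Lambda\ge4$, only depending on $n$, and $c>0$ such that almost surely, for all large $k$, the following holds. Let $Q_{4r}\subset Q$ and $(\log k)^3\le\theta\le ckr$. Let $Lu=0$ and $|u|\le e^{4\theta}$ in $Q_{4r}$. If $F=\{x\in Q_r:|u|\ge e^{-\theta}\}$ satisfies $k^n|F|\ge\theta$, then
\[
\big|\{x\in Q_{4r}:|u|\ge e^{-\Lambda\theta}\}\big|\ge cr|F|^{1-1/n}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} Round $\theta$ up to an integer, and tile $\R^n$ by cubical cells of side $\ell=\theta/\lceil k\rceil$. To each cell associate the concentric ball $B$ of radius $\sqrt n\,\ell$. Call a cell in $Q_{3r}$ \emph{active} if $\sup_B|u|\ge e^{-5\theta}$. If there are $A$ active cells, Lemma~\ref{half} shows that the measure to be estimated is at least $cA\ell^n$, for a suitable $\Lambda$.

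There are $cr/\ell$ nested cubes $D$, made of cells and centred within $C\ell$ of $x_0$, such that $Q_{2r}\subset D\subset Q_{3r}$ and their outermost layers of cells are disjoint. Choose one whose outermost layer contains $A'\le CA\ell/r$ active cells. Choose also $N\ge ck^n|F|$ points of $F$ at mutual distance at least $6/k$, and let $m=\lceil c_0N^{1-1/n}\rceil$, with $c_0$ a small dimensional constant. It suffices to prove
\begin{equation}\label{goal}
A'\theta^{n-1}\ge cm.
\end{equation}

\emph{Step 2: a finite list of sources.} Let $\chi\in C_c^\infty(D)$ be a standard cutoff equal to $1$ off the outermost layer. For $w=e^{-\kappa x_1}\chi u$ we have $Pw=e^{-\kappa x_1}[\Delta,\chi]u$. On an inactive cell the $H^1$ norm of $u$ is at most $k^Ce^{-5\theta}$.

Replace $k$ by the nearest point of $e^{-10\theta}\Z$. By \eqref{neumann} and \eqref{energy}, $u$ is within $e^{-5\theta}$ in $H^1(Q_{4r})$ of a solution for the new wavenumber. By Corollary~\ref{width}, on each active cell this solution is within $e^{-5\theta}$ in $H^1$ of an element of a net of cardinality $e^{C\theta^n}$. Therefore $\|Pw-f_0\|\le e^{-4\theta}$ for some $f_0$ in a finite list. Given $\lceil k\rceil$, $\theta$ and $A'$, the number of choices of the new wavenumber, of $D$, of the active cells in its layer and of $f_0$ is at most
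\begin{equation}\label{list}
\exp\big(C\theta(1+A'\theta^{n-1})\big).
\end{equation}
Each $f_0$ vanishes in $\frac78D$, and the nets depend only on the potential outside $\frac78D$.

Let $U=Gf_0$, so that $\|U-w\|\le e^{-4\theta}$. Using the local boundedness estimate for $u$ on balls of radius $1/k$, we obtain:
\begin{enumerate}[(a)]
\item $\|U\|_{L^2(Q\setminus D)}\le e^{-4\theta}$;
\item $|U|\ge ce^{-\theta}$ at $N$ points of $\frac23D$, at mutual distance at least $3/k$.
\end{enumerate}
Fix an item of the list, and freeze all variables except the $\alpha_z$ with bumps in $\frac34D$. We claim that (a) and (b) hold together with probability at most $e^{-\theta m}$. Grant this. If \eqref{goal} fails with a small $c$, then, $m$ being large, the product of this bound with \eqref{list} is at most $e^{-\theta}$. This is summable over $\lceil k\rceil,\theta,N,A'$, and the Borel--Cantelli lemma concludes the proof.

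\emph{Step 3: $N$ points radiate $m$ waves.} Assume (a) and (b). Lemma~\ref{ascent} gives $N$ variables with derivatives $\gamma_iG\beta_i$, where $|\gamma_i|\ge e^{-3\theta/2}$. Choose $y_i\in\operatorname{supp}\beta_i$. With normalized measure on the sphere, let
\[
\Gamma(x)=\int_{S^{n-1}}e^{\rmi k\omega\cdot x}d\omega,\qquad|\Gamma(x)|\le C(1+k|x|)^{-(n-1)/2}.
\]
The matrix $\Gamma_{ij}=\Gamma(y_i-y_j)$ is positive semidefinite with trace $N$. By separation, $\sum_{i,j}\Gamma_{ij}^2\le CN^{1+1/n}$. Its eigenvalues not less than $1/2$ add up to at least $N/2$, so by Schwarz's inequality there are at least $m$ of them. Let $\bc$ be a unit vector in the span of their eigenvectors, and put
\[
z_0(x)=\Big(\sum_{i,j}\Gamma_{ij}\bc_i\bc_j\Big)^{-1/2}\sum_j\bc_j\Gamma(x-y_j).
\]
Then $\sum\bc_iz_0(y_i)\ge1/\sqrt2$. Moreover $z_0$ is a superposition of plane waves with a density of unit $L^2$ norm, so $|z_0|\le1$ and $|\nabla z_0|\le k$.

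We use two estimates from \cite{AH}: $\|z_0\|_{L^2(Q)}\le Ck^{-(n-1)/2}$, and the outgoing resolvent of $\Delta+k^2$ has norm at most $C/k$ on $L^2(Q)$. Its real part and a Neumann series give $z_1$ with $L(z_0+z_1)=0$ in $Q$ and $\|z_1\|_{L^2(Q)}\le Ck^{-(n+1)/2}$. By local estimates at scale $1/k$,
\[
\sum_i\sup_{\operatorname{supp}\beta_i}|z_1|^2\le Ck^n\big(\|z_1\|^2+k^{-4}\|z_0\|^2\big)\le C/k.
\]

Let $\chi_1\in C_c^\infty(Q_{4r})$ equal $1$ on $D$, with gradient supported in the layer $\mathcal N$ of cells surrounding $D$. Put $z=e^{\kappa x_1}\chi_1(z_0+z_1)$ and $f=\sum\bc_ie^{-\kappa y_{i,1}}\beta_i$. Then $\langle P^*z,Gf\rangle=\langle z,f\rangle\ge1/2$. The function $P^*z$ is supported in $\mathcal N$ and has norm at most $Ck^2$. Hence
\[
\|Gf\|_{L^2(\mathcal N)}\ge ck^{-2}.
\]
On the other hand, if $f'$ vanishes in $\frac78D$, then $|G^*f'|\le Ck^{n/2}\|f'\|$ in $\frac34D$. By duality $\|Gf\|_{L^2(Q\setminus\frac78D)}\le Ck^n$, so $\nabla Gf$ has $L^2$ norm at most $Ck^{n+1}$ near $\mathcal N$. By Poincar\'e's inequality, the lower bound persists when $Gf$ is replaced by its averages on the cubes $q$. To keep these cubes away from $D$, we take for $\mathcal N$ the second layer around $D$ rather than the first.

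Thus the matrix $(\int_qG\beta_i)$, with $q\cap D=\emptyset$, has $m$ singular values not less than $k^{-C}$. So it has a minor of order $m$ and modulus at least $k^{-Cm}$. For these cubes $|U_q|\le e^{-4\theta}$, by (a). Lemma~\ref{bezout} applies with $S=2\theta m$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread}]
We iterate in the manner of De Giorgi. Assume $|u(x_0)|=1$. Let $J=\lceil n\log\log k\rceil$ and, for $0\le j\le J$,
\[
r_j=\Lambda^{j-J}r/\sqrt n,\qquad\theta_j=\Lambda^{j-J}\theta,\qquad F_j=\{x\in Q_{r_j}:|u|\ge e^{-\theta_j}\}.
\]
With $p_0=4+n\log\Lambda$ we have $\theta_0\ge(\log k)^3$. For $j<J$ we have $|u|\le e^{4\theta_j}$ on $Q_{4r_j}$. Lemma~\ref{half}, with $\theta_j/\Lambda_1$ in place of $\theta$ and $\ell=\theta_j/(\Lambda_1k)$, gives $k^n|F_j|\ge c\theta_j^n\ge\theta_j$. By Lemma~\ref{step}, the densities $d_j=|F_j|/r_j^n$ satisfy $d_{j+1}\ge cd_j^{1-1/n}$. Since $d_0\ge k^{-n}$ and $(1-1/n)^J\le1/\log k$, we conclude that $d_J\ge(c/e)^n$.
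\end{proof}

\section{Proofs of the stability and instability results}\label{s6}

\begin{lemma}\label{geom}
The functional $\A$ has a minimum $\A_0$, and the sets $W^\pm$ exist. Moreover:
\begin{enumerate}[i)]
\item For every $a>0$ there is $a'>0$ such that $\A(v)>\A_0+2a'$ whenever $|v|\le4$ and $\int_{W^-}|1-v|+\int_{\Omega\setminus W^+}|v|\ge a$.
\item For every $a'>0$ there are Morse functions $\psi^\pm$ on $\T$ with $\A(\psi^\pm)\le\A_0+a'$ and
\[
-1\le\psi^-\le1,\quad\psi^-<0\text{ on }\Sigma',\qquad0\le\psi^+\le2,\quad\psi^+>1\text{ on }\overline\Sigma.
\]
\item If $\psi$ is smooth and $v\in BV(\T)$ equals $\psi$ outside $\Omega$, then $\TV(v)-\TV(\psi)\ge\A(v)-\A(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use standard facts on $BV$, see \cite{Giu}. The functional is lower semicontinuous in $L^1$, so minimizers exist. By the coarea formula, a minimizer takes values in $[0,1]$ and almost all of its superlevel sets at levels in $(0,1)$ are minimizers. Since $\A(1_{F\cup F'})+\A(1_{F\cap F'})\le\A(1_F)+\A(1_{F'})$, minimizing sets are closed under union and intersection. Those of least and greatest volume are $W^\pm$, and every minimizer satisfies $1_{W^-}\le v\le1_{W^+}$. Now i) follows by compactness.

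For ii), choose a smooth $\gamma:\T\to[0,1]$, close to $1_\Sigma$ in $L^1(\partial\Omega)$, with $\gamma=0$ on $\Sigma'$ (respectively, $\gamma=1$ on $\overline\Sigma$). The minimum of $\int_\Omega|Dv|+\int_{\partial\Omega}|v-\gamma|$ equals the infimum of $\int_\Omega|\nabla\psi|$ over $\gamma+C_c^\infty(\Omega)$. Truncate an almost minimizing $\psi$ to $[0,1]$, subtract (respectively, add) a small constant, mollify, and perturb to a Morse function.

Finally, iii) follows from $|v-\psi|\ge|v-1_\Sigma|-|\psi-1_\Sigma|$ on $\partial\Omega$.
\end{proof}

We shall use the lemma as follows. Given $a$, take $a'$ from i) and $\psi=\psi^\pm$ from ii). Let $\Phi(v)$ be either $\int_{W^-}(1-v)$ or $\int_{O\setminus W^+}v$, and consider the weakly-$*$ compact sets
\begin{equation}\label{Ceps}
\mathcal C_\epsilon=\Big\{v:\ |v|\le4,\ \int_{\T\setminus\Omega}|v-\psi|\le\epsilon,\ \Phi(v)\ge a\Big\}.
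\end{equation}
On $\mathcal C_0$ we have $\TV>\TV(\psi)+a'$. By compactness and lower semicontinuity, the same holds on $\mathcal C_\epsilon$ for some $\epsilon>0$. Theorem~\ref{ldp} then gives
\begin{equation}\label{gap}
\Pro_{\alpha,g}(v\in\mathcal C_\epsilon)\le e^{-(\TV(\psi)+a')\Xi}.
\end{equation}

\begin{proposition}[Stability in measure]\label{measure}
Given $\gamma,a_0\in(0,1)$, there is $c>0$ such that almost surely, for all large $k$ and all integers $t\in[(\log k)^4,ck]$, every solution with $E\le1$ and $\eta\le e^{-t}$ satisfies
\[
\big|\{x\in W^-:|u(x)|>e^{-(1-\gamma)t}\}\big|\le a_0.
\]
\end{proposition}

\begin{proof}
In \eqref{Ceps} take $a=a_0\gamma/3$, $\psi=\psi^-$ and $\Phi(v)=\int_{W^-}(1-v)$. Let $\chi$ be smooth, zero near $\Sigma'$, and equal to $1$ outside a neighbourhood of $\Sigma'$ that has measure less than $a_0/4$ and on which $\psi<0$.

Suppose that $u$ violates the conclusion. By Green's formula,
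\[
L(\chi1_\Omega u)=1_\Omega[\Delta,\chi]u+f,\qquad\|f\|_{H^{-2}}\le C\eta,
\]
where $f$ is supported on $\Sigma$. Let $w_0=e^{-\kappa x_1}\chi1_\Omega u$. Let $w_1\in\mathcal H$ solve $(\nabla+\kappa e_1)^2w_1=e^{-\kappa x_1}f$, so that $\|w_1\|\le Ce^{-t}$. Then $w=w_0-w_1$ satisfies
\[
Pw=e^{-\kappa x_1}1_\Omega[\Delta,\chi]u-(k^2+V)w_1,\qquad\|e^{t\psi}Pw\|\le Ck^2.
\]
The last bound persists when $k$ is replaced by the nearest point of $e^{-2t}\Z$, and we make this replacement.

Put $\lambda=h^{2n}k^{-3}$, $f_0=0$ and $H_q=e^{-t\psi_q}$. By Lemma~\ref{lower} applied to $\lambda w$, with probability at least $e^{-(\TV(\psi)+o(1))\Xi}$ in $g$ we have
\[
\|e^{t\psi}(U-\lambda w_0)\|\le3.
\]
For these $g$ we show that $v\in\mathcal C_\epsilon$. Everywhere $v\le1$, and $v=\psi+o(1)$ on the cubes that do not meet $\Omega$. On every cube, $\|w_0\|_{L^2(q)}\le k^Ce^{-tv_q}$. The set
\[
F=\{x\in W^-:\chi=1,\ |u|>e^{-(1-\gamma)t}\}
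\]
has measure at least $3a_0/4$. The cubes with $|q\cap F|\ge a_0|q|/4$ cover a part of it of measure at least $a_0/2$, and on them $v\le1-\gamma+o(1)$. Hence $\Phi(v)\ge a$.

By \eqref{gap} and Fubini's theorem, for given $t$ and given rounded wavenumber, the potentials admitting such a $u$ have probability at most $e^{-a'\Xi/2}$. This is summable over $t$ and $k\in e^{-2t}\Z$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to treat countably many $K$ and $\delta$. Let $\gamma=(1-\delta)/2$, $3d=\operatorname{dist}(K,\partial W^-)$ and $E=1$. We claim that, if $c$ is small and $t\in[(\log k)^{p_0+1},ck]$ is an integer, then
\begin{equation}\label{claim}
\eta\le e^{-t}\quad\Longrightarrow\quad\sup_K|u|\le e^{-\delta t}.
\end{equation}
Suppose instead that $|u(x_*)|>e^{-\delta t}$ for some $x_*\in K$. On $\overline{B_{2d}(x_*)}$ we have $|u|\le k^n$. Let $x_0$ maximize $|u(x)|e^{-2t|x-x_*|/d}$ there. Then $|x_0-x_*|\le d$, $|u(x_0)|>e^{-\delta t}$, and $|u(x)|\le e^{2t|x-x_0|/d}|u(x_0)|$ in $B_d(x_0)$. Apply Theorem~\ref{spread} with $\theta=\gamma t$ and $r=\gamma d/2$. It gives $|u|>e^{-(1-\gamma)t}$ on a subset of $W^-$ whose measure is bounded below independently of $k$ and $t$. This contradicts Proposition~\ref{measure} with a small $a_0$, and proves \eqref{claim}.

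Now let $t$ be the integer part of $\min\{\log(1/\eta),ck\}$. If $t\ge(\log k)^{p_0+1}$, then \eqref{claim} gives \eqref{stab}, with a smaller $c$. Otherwise $\eta\ge\exp(-2(\log k)^{p_0+1})$, and \eqref{stab} follows from $\sup_K|u|\le k^n$, with $p=p_0+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
It suffices to treat countably many balls $O$, countably many $\delta$, and integers $t$. By our choice of representative, $|O\setminus W^+|>0$. In \eqref{Ceps} take $a=\delta|O\setminus W^+|/3$, $\psi=\psi^+$ and $\Phi(v)=\int_{O\setminus W^+}v$. Let $f_0=0$, let $H_q=e^{-3t}$ if $q$ meets $\overline\Omega$, and let $H_q=e^{-t\psi_q}$ otherwise.

Call $g$ \emph{good} if $\|e^{t\psi}U\|\le2$. For good $g$ we have $v=\psi+o(1)$ on the cubes not meeting $\overline\Omega$. If moreover $\|U\|_{L^2(O)}\le e^{-\delta t/2}$, then $v\ge\delta/2-o(1)$ on the cubes contained in $O$, and so $v\in\mathcal C_\epsilon$. By Lemma~\ref{lower} and \eqref{gap}, the potentials for which this happens for every good $g$ have probability at most $e^{-a'\Xi/2}$. Hence almost surely, for all large $k\in e^{-4t}\Z$ and all $t$ in the stated range, some good $g$ has $\|U\|_{L^2(O)}>e^{-\delta t/2}$.

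For an arbitrary large $k$, take the source given by the nearest point of $e^{-4t}\Z$, delete its part in the cubes meeting $\overline\Omega$, and apply $G$ at wavenumber $k$. By \eqref{neumann}, the resulting function $\widetilde U$ differs from $U$ by $O(e^{-3t})$ in $L^2$. Thus $\|e^{t\psi}\widetilde U\|+\|e^{t\psi}P\widetilde U\|\le C$, whence $\|e^{t\psi}\widetilde U\|_{H^2}\le Ck^2$. The function $u=k^{-5}e^{\kappa x_1}\widetilde U$ solves $Lu=0$ in $\Omega$. Since $\psi\ge0$, and $\psi>1$ near $\overline\Sigma$, it has $E\le1$ and $\eta\le e^{-t}$. Finally $\|u\|_{L^2(O)}\ge\frac12k^{-5}e^{-\delta t/2}\ge e^{-\delta t}$.
\end{proof}

\end{document}
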